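\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newcommand{\SA}{\mathrm{SA}}
\newcommand{\ISA}{\mathrm{ISA}}
\newcommand{\lo}{\mathit{lo}}
\newcommand{\hi}{\mathit{hi}}
\newcommand{\len}{\mathrm{len}}
\newcommand{\tail}{\mathrm{tail}}
\newcommand{\dd}{\mathinner{.\,.}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}

\begin{document}

\title{Suffix-array access in Lempel-Ziv space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
The suffix array of a highly repetitive string can be stored in compressed space, but the known bounds exceed the size $z$ of the LZ77 parse by a logarithmic factor in the worst case. We show that whenever a parse gives fast access to characters, asymptotically the same space gives fast access to the suffix array. Specifically, if a string of length $n$ has a bidirectional parse with $t$ phrases and height $h$, then $O(t)$ words support access to its suffix array and inverse suffix array in $(h\log n)^{O(1)}$ time. We then show that any bidirectional parse with $b$ phrases, whatever its height, yields a structure of $O(b\log_\tau(n/b))$ words with query time $O(\tau\log^{O(1)}n)$. In particular, $O(z)$ words suffice for $O(n^\epsilon)$ time and $O(z\log n/\log\log n)$ words suffice for polylogarithmic time. Finally, we make the queries incongruity-sensitive: with $O(b\log\log n)$ words they take $O(\ell^\epsilon\log^{O(1)}n)$ time, where $\ell$ is the length of the longest repeated substring containing the first character of the queried suffix.
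\end{abstract}

\section{Introduction}
\label{sec:introduction}

Many representations of a repetitive string $S[1\dd n]$ let us extract any character in polylogarithmic time without asymptotically increasing their size. They include grammars~\cite{BLRSSW15}, LZ-End parses~\cite{KS22,BG26} and parses of bounded height~\cite{BFHMP24,LMN24}, in which every character is only a few copies away from an explicit one. It is a long-standing question whether the LZ77 parse, of size $z$, is among them (see~\cite{DK26}). Grammars and LZ-End parses can be $\Omega(\log n)$ times larger than $z$~\cite{BGJLTZ26}, but parses of bounded height do better. Shibata and Fujie~\cite{SF26} showed that, in the worst case, limiting the height to $n^\epsilon$ costs a constant factor over $z$, and limiting it to $\log^c n$ with $c>1$ costs a factor $\Theta(\log n/\log\log n)$. Cicalese et al.~\cite{CLGNPU26} asked instead which characters are easy to reach. From a bidirectional parse with $b$ phrases they built a structure of $O(b\log_w(n/b))$ words that returns $S[q]$ in $O(h_q+\log_w\ell_q)$ time. Here $w$ is the word size, $h_q$ is the height of $S[q]$, and $\ell_q$ is the length of the longest repeated substring containing it.

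Many string algorithms need more than characters: they need the suffix array $\SA$ and its inverse $\ISA$. Gagie et al.~\cite{GNP20} gave access to both in $O(r\log(n/r))$ words, where $r$ is the number of runs in the Burrows-Wheeler transform. Kempa and Kociumaka~\cite{KK23} reduced the space to $O(\delta\log\frac{n\log\sigma}{\delta\log n})$ words, with $O(\log^{4+\epsilon}n)$ query time, where $\sigma$ is the alphabet size and $\delta$ the substring complexity. Their bound is optimal as a function of $\delta$. It is $\Theta(z\log n)$, however, whenever $\delta=\Theta(z)$ and $z\le n^{1-\Omega(1)}$. It thus remained possible that, among the smallest representations supporting random access, suffix arrays need more space than characters. In this paper we show that, for every representation given by a parse, they do not.

In Section~\ref{sec:prelims} we fix our notation. In Section~\ref{sec:shallow} we prove that any parse with $t$ phrases and height $h$ can be extended, within $O(t)$ words, to support access to $\SA$ and $\ISA$, and hence suffix-tree navigation, in $(h\log n)^{O(1)}$ time. In Section~\ref{sec:arbitrary} we remove the dependence on the height, obtaining $O(b\log_\tau(n/b))$ words and $O(\tau\log^{O(1)}n)$ time for any $\tau\ge2$. This gives suffix arrays in $O(z)$ or $O(r)$ words with $O(n^\epsilon)$ query time. It also gives polylogarithmic query time in the space Cicalese et al.\ use for character access, which is $O(z\log n/\log\log n)$ words. Up to polylogarithmic factors in the time, these bounds match those that follow from~\cite{SF26} for extracting a single character. In Section~\ref{sec:sensitive} we show that suffixes starting at incongruous characters, those with small $\ell_q$, are cheaper to handle.

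Our query algorithm follows the prefix-doubling scheme of Kempa and Kociumaka~\cite{KK22,KK23}. It needs a weighted set of sampled positions at each of $\log n$ scales, while we can afford only $O(1)$ bits per phrase at each scale. The two main new ingredients are a way to recover the samples from so few bits (Lemma~\ref{lem:anchors}) and a way to compute their weights from an arbitrary parse, which has nothing like a grammar's nonterminal frequencies (Lemmas~\ref{lem:load} and~\ref{lem:contexts}). We then search the samples without storing them by means of function inversion~\cite{Hel80,FN99}, which has been used before to search implicit point sets~\cite{ACDI23} and to shrink text indexes~\cite{BBM26}.

Our improvements are in space. The exponents hidden in the query times are absolute constants, but they are much larger than that of~\cite{KK23}. The structures can be built in expected time polynomial in $n$, and we do not claim construction in compressed time. We do not settle whether $O(z)$ words allow polylogarithmic time for all queries.

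\section{Preliminaries for parses}
\label{sec:prelims}

We write $[i,j]$ and $[i,j)$ for integer intervals, and $S[i\dd j]$ and $S[i\dd j)$ for the corresponding substrings. As in~\cite{CLGNPU26}, $\log_dx$ stands for $\max(1,\log_dx)$ in asymptotic bounds. We work in the word RAM with words of $\Theta(\log n)$ bits. Query times are worst-case, and the space of a structure is what it stores between queries.

The characters of $S$ are integers in $[0,\sigma)$, with $\sigma\le n^{O(1)}$. We assume that $S[n]=\$$ is smaller than all the other characters of $S$, which costs at most one extra phrase, and we set $S[p]=\$$ for $p\notin[1,n]$. The suffix of lexicographic rank $i$ starts at $\SA[i]$, and $\ISA$ is the inverse permutation. We let $\ell_q$ be the length of the longest repeated substring covering position $q$, or 1 if there is none. By the theorem of Fine and Wilf~\cite{FW65}, if a string of length at least $2\pi$ has smallest period $\pi$, then so does each of its substrings of length at least $2\pi$. Moreover, two of its substrings of length $\pi$ are equal exactly when their starting positions are congruent modulo $\pi$.

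A (bidirectional) \emph{parse}~\cite{SS82} partitions $[1,n]$ into $t$ \emph{phrases} $[x_i,x_{i+1})$. A phrase is either \emph{explicit}, with $O(\log_\sigma n)$ characters stored in $O(1)$ words, or \emph{copied} from a \emph{source} $[y_i,y_i')\subseteq[1,n]$ with the same contents. In the second case we put $s_i=y_i-x_i$ and $f(q)=q+s_i$ for each $q$ in the phrase. The \emph{chain} of $q$ is $q,f(q),f^2(q),\ldots$, and every chain must end in an explicit phrase. The LZ77 parse is an example, with all $s_i<0$.

\begin{definition}
A \emph{stay} is a maximal sequence of consecutive elements of a chain that lie in one phrase. The \emph{height} $h$ of a parse is the largest number of stays in any chain.
\end{definition}

A stay is an arithmetic progression, and it has more than one element only if the phrase overlaps its source. We can skip it with one binary search and one division. Up to an additive 1, our height is that of Bannai et al.~\cite{BFHMP24} for their parses, and it is never larger than that of~\cite{CLGNPU26}, who count every step.

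The \emph{$R$-context} of $q$ is $S[q-R\dd q+R]$. The \emph{fringe} $F_R$ consists of the explicit phrases together with the first $R$ and last $R$ positions of each copied phrase. If $q\notin F_R$, then $q$ and $f(q)$ have the same $R$-context. Every position of $[1,n]$ within distance $R'$ of $F_R$ belongs to $F_{R+R'}$.

\section{Suffix-array access with shallow parses}
\label{sec:shallow}

Throughout this section we fix a parse with $t$ phrases and height $h$, and \emph{quickly} means in $(h\log n)^{O(1)}$ time.

\begin{theorem}\label{thm:shallow}
For every parse of $S[1\dd n]$ with $t$ phrases and height $h$, $O(t)$ words suffice to compute any entry of $\SA$ or $\ISA$ in $(h\log n)^{O(1)}$ time.
\end{theorem}

The space is optimal as a function of $t$ when $t\le n^{1-\Omega(1)}$, because there are $2^{\Omega(t\log n)}$ binary strings with $\Theta(t)$ runs, and each has a parse of size $O(t)$ and height 2. Every run-length grammar can be turned into a parse of proportional size and height $O(\log n)$~\cite{BFHMP24}, and the smallest one has size $O(\delta\log\frac{n\log\sigma}{\delta\log n})$~\cite{KNP23}, so the theorem includes the space bound of~\cite{KK23}.

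We build the structure in a constant number of layers. Each makes $(h\log n)^{O(1)}$ calls to earlier layers, so the final exponent is a constant. The first layer is standard.

\begin{lemma}\label{lem:basic}
With $O(t)$ words we can quickly
(a) find, given $q$ and $R$, the first position of $F_R$ on the chain of $q$, which has the same $R$-context as $q$; and
(b) extract any character, and compute the longest common extension (LCE) of two positions in either direction.
\end{lemma}

\begin{proof}
For (a), while $q\notin F_R$ we use a division to jump to the first element of the chain outside $[x_i+R,x_{i+1}-R)$, where $i$ is the phrase of $q$. That element is in $F_R$ or starts a new stay.

For (b) we use Karp-Rabin fingerprints~\cite{KR87}. Modulo a prime larger than $n^4+\sigma$, there is a base $\theta\neq0$ for which distinct substrings of equal length have distinct fingerprints, since each of at most $n^3$ pairs excludes fewer than $n$ bases. Let $\Phi(q)=\sum_{p=1}^qS[p]\theta^p$. We store all the values $\Phi(x_i-1)$ and $\Phi(y_i-1)$. For $q$ in a copied phrase $i$,
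\[\Phi(q)-\Phi(x_i-1)=\theta^{-s_i}\bigl(\Phi(f(q))-\Phi(y_i-1)\bigr).\]
We iterate this affine map over a stay by repeated squaring, and finish by scanning an explicit phrase. This gives $\Phi(q)$ and $S[q]$. We can therefore test substrings for equality and find LCEs by binary search.
\end{proof}

The second layer searches lists that are too long to store. An \emph{implicit list} consists of at most $t(h\log n)^{O(1)}$ numbered items. Each item has $O(1)$ \emph{attributes}, taken from totally ordered sets, and $O(1)$ integer \emph{weights} of $O(\log n)$ bits. Given item numbers, we must be able to compute weights and compare attributes quickly. A \emph{box} prescribes an interval for each attribute, such that we can quickly tell whether an item falls before, inside or after it. We prove the next lemma in Appendix~\ref{app:boxes}. It is a comparison-based, weighted version of results of Aronov et al.~\cite{ACDI23}.

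\begin{lemma}\label{lem:boxes}
For any implicit list, $O(t/\log n)$ additional words suffice to quickly sum a weight over the items in a box, find an item in a nonempty box, and find the item of a given rank in the order of an attribute.
\end{lemma}

We will also need sums of quotients. Suppose each item has a weight $\omega$, an integer $\alpha$ and a modulus $\pi$, and all the items in the queried box have the same modulus. For any integer $\beta$ given with the query,
\begin{equation}\label{eq:floor}
\left\lfloor\frac{\alpha-\beta}{\pi}\right\rfloor=\left\lfloor\frac{\alpha}{\pi}\right\rfloor-\left\lfloor\frac{\beta}{\pi}\right\rfloor-\mathbf 1[\,\alpha\bmod\pi<\beta\bmod\pi\,].
\end{equation}
If we include $\alpha\bmod\pi$ among the attributes and $\omega\lfloor\alpha/\pi\rfloor$ among the weights, then three box sums give the sum of $\omega\lfloor(\alpha-\beta)/\pi\rfloor$ over the box.

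Next we sample positions consistently at every scale. The construction, given in Appendix~\ref{app:hierarchy}, is a variant of locally consistent parsing~\cite{CV86,MSU97} in which long pieces wait for later levels, as in~\cite{KNP23}. We call the elements of the sets $A_k$ \emph{anchors}.

\begin{lemma}\label{lem:hierarchy}
There are sets $\mathbb Z=A_0\supseteq A_1\supseteq\cdots\supseteq A_{\lceil\log n\rceil}$ and an integer $D=O(\log n)$ such that, for every $k$,
\begin{enumerate}
\item[(a)] distinct elements of $A_k$ differ by at least $2^k$;
\item[(b)] whether $a\in A_k$ depends only on the $(4\cdot2^k)$-context of $a$;
\item[(c)] if $u\le v$ and $[u-D2^k,v+D2^k]$ is disjoint from $A_k$, then $S[u\dd v]$ has a period less than $2^k$.
\end{enumerate}
\end{lemma}

Storing the anchors near all phrase boundaries would take $O(t\log n)$ words. We store only the approximate position of each one. Because the sets are nested, its exact position can be recovered from a copy of it one level down. This is reminiscent of how Chazelle~\cite{Cha88} recovers a coordinate from one bit per level of a range tree.

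\begin{lemma}\label{lem:anchors}
With $O(t)$ words we can quickly list $A_k\cap I$, given $k$ and an interval $I\subseteq[1,n]$ of length at most $2^k$.
\end{lemma}

\begin{proof}
The case $k=0$ is trivial. For $k\ge1$, cut $[1,n]$ into \emph{$k$-cells} of length $\max(1,2^{k-2})$, the last possibly shorter. For each phrase and each $k\ge1$, we store one bit for every $k$-cell that meets the phrase's part of $F_{6\cdot2^k}$, saying whether the cell contains an element of $A_k$. A copied phrase needs $O(1)$ bits per level, and an explicit phrase needs $O(1+2^{-k}\log n)$. Each phrase thus needs $O(\log n)$ bits in all.

To \emph{relocate} $I$, we apply Lemma~\ref{lem:basic}(a) with $R=5\cdot2^k$ to its left end $q$, obtain $q'$, and translate $I$ by $q'-q$. The resulting interval $I'$ lies in $[1,n]$, since it is either $I$ or part of a source. Hence $I'\subseteq F_{6\cdot2^k}$, and we have the bits of all the $k$-cells that meet it. By Lemma~\ref{lem:hierarchy}(b), the translation maps $A_k\cap I$ onto $A_k\cap I'$.

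We first define a procedure $\mathrm{Find}(k,I)$. It is given an interval of length at most $\max(1,2^{k-1})$ that is promised to contain an element of $A_k$, necessarily unique, and it returns that element. If $|I|=1$ there is nothing to do. Otherwise $k\ge2$, and we relocate $I$ to $I'$, which contains some $a'\in A_k$. The cell $C$ containing $a'$ is the only $k$-cell meeting $I'$ whose bit is set. Indeed, another would contain a second element of $A_k$ at distance less than $2^{k-1}+2^{k-2}$ from $a'$. So we can identify $C$. Since $a'\in A_{k-1}$ and $|C|\le2^{k-2}$, the call $\mathrm{Find}(k-1,C)$ returns $a'$, and we translate it back. There is only one recursive call per level.

To list $A_k\cap I$, we relocate $I$ and call $\mathrm{Find}(k-1,C)$ for each of the $O(1)$ $k$-cells $C$ that meet $I'$ and have their bit set. We keep the results lying in $I'$ and translate them back.
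\end{proof}

The anchors also reveal periods, and they single out one rotation of each period.

\begin{lemma}\label{lem:period}
Given $k$ and a substring $W$ of $S[1\dd n]$ of length at least $(D+8)2^k$, we can quickly decide whether $W$ has a period less than $2^k$. If it does, we can find its smallest period $\pi$ and an occurrence in $W$ of a string of length $\pi$, called its \emph{root}. The root depends only on the set of rotations of the first $\pi$ characters of $W$.
\end{lemma}

\begin{proof}
Let $I_j$ be the interval of positions whose $(4\cdot2^j)$-contexts lie inside the given occurrence of $W$. Suppose $\pi<2^k$, and let $j=\lfloor\log_2\pi\rfloor<k$. Then $|I_j|\ge2\pi+2D2^j$. Every substring of $W$ of length $2\pi$ has smallest period $\pi\ge2^j$, so $I_j$ meets $A_j$ by Lemma~\ref{lem:hierarchy}(c).

By Lemma~\ref{lem:hierarchy}(b), whether $a\in I_j$ belongs to $A_j$ depends only on the rotation $S[a\dd a+\pi)$. If two rotations qualified, there would be two elements of $A_j$ at distance at most $\pi/2<2^j$. So exactly one qualifies, and we take it as the root. In particular, the first two elements of $A_j\cap I_j$ are $\pi$ apart and lie among the first $2^{j+2}$ positions of $I_j$.

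We try every $j<k$, look for those two elements with Lemma~\ref{lem:anchors}, and test their difference with an LCE query. The smallest difference below $2^k$ that is a period of $W$ is $\pi$. If there is none, then $W$ has no period below $2^k$.
\end{proof}

We now turn to counting. For use in Section~\ref{sec:sensitive}, we give each position $p$ an integer \emph{mass} $\mu(p)\in[0,n]$, and we assume that $\mu$ changes value only $O(t)$ times along $[1,n]$. For Theorem~\ref{thm:shallow} all masses are 1. The \emph{load} $c(q)$ is the total mass of the positions whose chains contain $q$, so
\begin{equation}\label{eq:load}
c(p)=\mu(p)+\sum_{q:\,f(q)=p}c(q).
\end{equation}
Evaluating this recurrence directly can visit $\Omega(n)$ positions. Its discrete derivative, however, is supported on only $O(t)$ chains.

\begin{lemma}\label{lem:load}
With $O(t)$ words we can quickly compute any $c(q)$.
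\end{lemma}

\begin{proof}
Put $c(0)=\mu(0)=0$ and $\Delta(p)=c(p)-c(p-1)$. Subtracting~\eqref{eq:load} at $p-1$ from~\eqref{eq:load} at $p$ gives
\[\Delta(p)=\mu(p)-\mu(p-1)+\sum_{i:\,p=y_i}c(x_i)-\sum_{i:\,p=y'_i}c(x_{i+1}-1)+\sum_{i:\,y_i<p<y'_i}\Delta(p-s_i).\]
We record the terms outside the last sum as $O(t)$ \emph{seeds}, each consisting of a position and a weight. They are $(p,\mu(p)-\mu(p-1))$ wherever $\mu$ changes, $(y_i,c(x_i))$ for each copied phrase, and $(y'_i,-c(x_{i+1}-1))$ for each copied phrase with $y'_i\le n$.

The last sum ranges over the positions $q$ with $f(q)=p$ that do not start a phrase. Define the \emph{trail} of a seed as the chain of its position, stopped at the first element that starts a phrase, if there is one; that element is included. Since $f$ has no cycles, unrolling the recurrence gives
\begin{equation}\label{eq:trail}
\Delta(p)=\text{the total weight of the seeds whose trails contain $p$.}
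\end{equation}
Hence $c(q)$ is the sum, over all seeds, of the seed's weight times the number of elements of its trail that are at most $q$.

We store the seeds and form an implicit list with $h$ items per seed, one for each stay of its trail, padded with items of weight 0. We can compute any item quickly by following the trail. An item has its seed's weight $\omega$, and is a progression with minimum $u$, maximum $v$ and modulus $\pi=|s_i|$, where $i$ is its phrase. For an explicit phrase we take $\pi=1$.

Items with $v\le q$ contribute $\omega((v-u)/\pi+1)$ each, which is a box sum. Items with $u\le q<v$ contribute $\omega(\lfloor(q-u)/\pi\rfloor+1)$ each. All of the latter lie in the phrase containing $q$, so they share a modulus, and we apply~\eqref{eq:floor} with $\alpha=-u$ and $\beta=-q$. The other items contribute nothing. Lemma~\ref{lem:boxes} completes the proof.
\end{proof}

It is classical that every substring has an occurrence near a phrase boundary~\cite{KU96}. With the loads we can also do all our counting near boundaries, provided we allow negative terms.

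\begin{lemma}\label{lem:contexts}
Let $R\ge1$ and $M\subseteq[1,n]$, and suppose we can quickly list the elements of $M$ in any interval of length $R$. Let the elements of $M$ have attributes and weights as in an implicit list. Suppose that these, and membership in $M$, depend only on the $R$-context. Then, with $O(t/\log n)$ additional words, we can quickly
\begin{enumerate}
\item[(a)] sum a weight over the elements of $M$ in a box;
\item[(b)] given a box, an attribute and $j$, find an element of $M$ in the box that has the $j$th smallest value of that attribute among the elements in the box.
\end{enumerate}
In both operations an element $a$ is counted $\mu(a)$ times.
\end{lemma}

\begin{proof}
Let $\varphi$ be a function on $[1,n]$ that depends only on the $R$-context. Multiplying~\eqref{eq:load} by $\varphi(p)$ and summing over $p$ gives
\begin{equation}\label{eq:signed}
\sum_{p=1}^n\mu(p)\varphi(p)=\sum_{q=1}^nc(q)\bigl(\varphi(q)-\varphi(f(q))\bigr)=\sum_{q\in F_R}c(q)\bigl(\varphi(q)-\varphi(f(q))\bigr),
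\end{equation}
where $\varphi(f(q))$ is read as 0 if $q$ is in an explicit phrase.

For every $q\in F_R$, we create an item at position $q$ with coefficient $c(q)$ if $q\in M$, and an item at position $f(q)$ with coefficient $-c(q)$ if $f(q)\in M$. An item has the attributes of its position. Its weights are those of its position, together with a unit weight, multiplied by its coefficient. We can quickly list the items arising from any one phrase. We pad these lists to a common length with dummy items, which come last in every order and belong to no box, and obtain an implicit list to which we apply Lemma~\ref{lem:boxes}.

For (a), let $\varphi$ equal the weight on the elements of $M$ in the box, and 0 elsewhere. By~\eqref{eq:signed}, the answer is the sum over the items in the same box.

For (b), some element of positive mass in the box has the required value. Applying~\eqref{eq:signed} to the indicator of its $R$-context shows that some item has the same context. That item is in the box and has the required value. We can therefore find the value by binary search over the items in the order of the attribute, using (a) to count the elements of the box up to each candidate. We then find an item in the box with that value and return its position.
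\end{proof}

We can now assemble the structure. The division into cases, and the use of roots, tails and signs in the periodic case, follow~\cite{KK22,KK23}.

\begin{proof}[Proof of Theorem~\ref{thm:shallow}]
Let $H$ be the least power of two with $H\ge4(D+8)$. For each power of two $L\le n$, we put $R=3L$ and define a set $M_L$. If $L\le H$, then $M_L=[1,n]$. Otherwise $L=H2^k$ with $k\ge1$, and we call a string of length at least $L/4$ \emph{periodic} if it contains no $\$$ and has a period less than $2^k$. Lemma~\ref{lem:period} applies to strings of this length. A position $a\in[1,n]$ is a \emph{right break} if $S[a-L/2\dd a)$ is periodic, with smallest period $\pi$, and $S[a]\ne S[a-\pi]$. \emph{Left breaks} are defined symmetrically. The set $M_L$ consists of the breaks and of $A_k\cap[1,n]$.

Membership in $M_L$ depends only on the $R$-context. We can list the anchors in an interval of length $R$ with $3H$ applications of Lemma~\ref{lem:anchors}. To list the breaks, note that the periodic string next to a break contains a block $S[iL/4\dd(i+1)L/4)$ with the same smallest period. We test the $O(1)$ blocks near the interval, extend the period of each periodic one in both directions with LCE queries, and check the positions where it fails.

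We apply Lemma~\ref{lem:contexts} to $M_L$ with two attributes: the reverse of $S[a-R\dd a)$, and the \emph{right context} $S[a\dd a+R]$. For $L>H$ we also apply it to the set of right breaks. Besides its right context, a right break $a$ with period $\pi$ has the following attributes:
\begin{itemize}
\item the root of $S[a-L/2\dd a)$;
\item its \emph{sign}, which is negative if $S[a]<S[a-\pi]$ and positive otherwise;
\item $\len(a)$, the largest $d\le R$ such that $S[a-d\dd a)$ has period $\pi$;
\item $\tail(a)$, the integer in $[0,\pi)$ such that the root occurs at $a-\tail(a)-\pi$.
\end{itemize}
We add what is needed to use~\eqref{eq:floor} with $\alpha=\len(a)-\tail(a)$ and with $\alpha=-\tail(a)$. All of these depend only on the $R$-context and can be computed quickly. There are $O(\log n)$ values of $L$, so the total space is $O(t)$.

\paragraph{Rounds.}
The \emph{target} is the suffix starting at $q$ in a query $\ISA[q]$, or the suffix of rank $i$ in a query $\SA[i]$. Before round $L$, we know a position $p$ such that $P=S[p\dd p+L)$ is a prefix of the target, padded with $\$$, and we know the range $[\lo,\hi]$ of ranks of the suffixes starting with $P$. In an $\ISA$ query we always have $p=q$. If $\lo=\hi$, then the target has position $p$ and rank $\lo$, and we stop. Otherwise $P$ is repeated, so it contains no $\$$, and the round must establish the invariant for $2L$.

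A \emph{group} is a set of suffixes with consecutive ranks that agree on their first $d$ characters, for some $d<2L$, and whose starting positions are exactly the numbers $a-d$ for $a$ in some box. Suppose we know the box and the first rank of a group that contains every suffix agreeing with the target on $2L$ characters. The right contexts of the positions $a$ are nondecreasing in the order of the suffixes. So in an $\SA$ query, Lemma~\ref{lem:contexts}(b) returns a position $a$ in the box whose right context is that of the target, and we set $p=a-d$. In either kind of query, Lemma~\ref{lem:contexts}(a) then counts the positions in the box whose right contexts, cut to length $2L-d$, are smaller than $S[p+d\dd p+2L)$, and those for which they are equal to it. This gives the new range.

The same procedure, applied to all of $M_1$ with $d=0$ and contexts cut to length 1, establishes the invariant for $L=1$. It remains to find the groups.

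\paragraph{Rounds in which $L\le H$ or $P$ is not periodic.}
We find $d\in[0,L)$ such that $p'+d\in M_L$ for every occurrence $p'$ of $P$. If $L\le H$, we take $d=0$. Otherwise we look for an element $p+d$ of $A_k$ whose $(4\cdot2^k)$-context lies inside $S[p\dd p+L)$. By Lemma~\ref{lem:hierarchy}(b), any such $d$ will do.

If there is none, then the middle half of $P$ is periodic by Lemma~\ref{lem:hierarchy}(c), because $L/4\ge(D+4)2^k$. We extend its smallest period in both directions. Since $P$ is not periodic, the period fails on some side at a position $p+d$ inside $P$. This position is a break. The characters that witness this lie in $P$, so $p'+d$ is a break for every occurrence $p'$.

The occurrences of $P$ are now exactly the positions $a-d$ such that $a\in M_L$ is preceded by the first $d$ characters of $P$ and its right context starts with the remaining ones. These conditions define a box, so the occurrences form a group with first rank $\lo$.

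\paragraph{Rounds in which $L>H$ and $P$ is periodic.}
Let $\pi$ be the smallest period of $P$ and $X$ its root, and let $\eta\in[0,\pi)$ be such that $X$ occurs at $p+\eta$. The \emph{extent} of an occurrence $p'$ of $P$ is the length $d\ge L$ of the longest prefix of $S[p'\dd n]$ with period $\pi$. Then $p'+d$ is a right break, and we give $p'$ its sign. Two suffixes with different extents first differ where the shorter extent ends. Hence $[\lo,\hi]$ consists of the negative occurrences by increasing extent, followed by the positive occurrences by decreasing extent.

For $L\le d\le R$, the position $a-d$ is an occurrence of $P$ with extent $d$ if and only if
\begin{equation}\label{eq:extent}
a\text{ is a right break with root }X,\qquad\len(a)\ge d,\qquad d\equiv\eta+\tail(a)\pmod\pi.
\end{equation}
Indeed, by Lemma~\ref{lem:period}, both statements say that $S[a-d\dd a)$ has period $\pi$, has $X$ at offset $\eta$, and is followed by a character that breaks the period. Thus, for $L-1\le e\le R$, a right break $a$ with root $X$ and $\len(a)\ge L$ accounts for exactly
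\[\left\lfloor\frac{\min(e,\len(a))-\tail(a)-\eta}{\pi}\right\rfloor-\left\lfloor\frac{L-1-\tail(a)-\eta}{\pi}\right\rfloor\]
occurrences of extent at most $e$. Treating $\len(a)\le e$ and $\len(a)>e$ separately, we can sum this quantity over the breaks of either sign by~\eqref{eq:floor} and Lemma~\ref{lem:contexts}(a). We obtain the numbers $N^-(e)$ and $N^+(e)$ of negative and positive occurrences of extent at most $e$.

By~\eqref{eq:extent}, the occurrences with a given sign and a given extent $d\le R$ correspond to a box. If $d<2L$ they form a group, whose first rank is $\lo+N^-(d-1)$ for the negative sign and $\hi-N^+(d)+1$ for the positive sign. We determine whether the target has extent less than $2L$ and, if so, its sign and extent. In an $\ISA$ query we use an LCE query, and in an $\SA$ query we use binary search on $N^-$ and $N^+$. If the extent is less than $2L$, we have the group we need.

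Otherwise, the suffixes agreeing with the target on $2L$ characters are those of extent at least $2L$, and the new range is
\[[\,\lo+N^-(2L-1),\ \hi-N^+(2L-1)\,].\]
An $\SA$ query still needs the position of one of them. Moving any of them to the right by a suitable multiple of $\pi$ gives an occurrence with extent in $[2L,2L+\pi)\subseteq[2L,R]$. So binary search on $N^-$ and $N^+$ finds a sign and an extent $d\in[2L,R]$ whose box has a positive count. Lemma~\ref{lem:contexts}(b) returns a position $a$ in that box, and we set $p=a-d$.

Each round runs quickly. If the target starts at $q$, then round $L$ is executed only when $L\le\ell_q$, so there are $O(\log\ell_q)$ rounds.
\end{proof}

\begin{corollary}\label{cor:tree}
Within the bounds of Theorem~\ref{thm:shallow} we can also access the LCP array and the Burrows-Wheeler transform, count the occurrences of any substring $S[i\dd j]$, and support the suffix-tree operations string depth, parent, child, suffix link and lowest common ancestor.
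\end{corollary}

\begin{proof}
The two arrays need only $\SA$ and Lemma~\ref{lem:basic}(b). The range of ranks of the suffixes starting with $S[i\dd j]$ is found by binary search with LCE queries. We represent a suffix-tree node by its range. The string depth of an internal node, or of a lowest common ancestor, is the LCE of the two extreme suffixes involved. The string depth of a parent is the larger of the LCP values at the borders of the range. In each of these cases, and for suffix links, the label of the node we want is a known substring, whose range we compute. A child is found by binary search on the next character.
\end{proof}

\section{Suffix-array access with arbitrary parses}
\label{sec:arbitrary}

The height of an LZ77 parse, or of a smallest bidirectional parse, can be polynomial in $n$. For parses whose sources lie to the left, Shibata and Fujie~\cite{SF26} showed how to trade size for height. We need their trade-off for bidirectional parses, and in a form that can be restricted to a fringe, so we prove the following version in Appendix~\ref{app:height}. Here $\#$ is a new character, larger than $\$$.

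\begin{lemma}\label{lem:height}
Consider a parse of $S$ with $b$ phrases, and integers $\tau\ge2$ and $J\ge1$. The string obtained from $S$ by replacing every character outside $F_{\tau^J}$ with $\#$ has a parse with $O(bJ)$ phrases and height $O(\tau J)$.
\end{lemma}

\begin{theorem}\label{thm:arbitrary}
For every parse of $S[1\dd n]$ with $b$ phrases and every $\tau\ge2$, $O(b\log_\tau(n/b))$ words suffice to compute any entry of $\SA$ or $\ISA$, and to answer the queries of Corollary~\ref{cor:tree}, in $O(\tau\log^{O(1)}n)$ time.
\end{theorem}

\begin{proof}
We split the copied phrases so that none is longer than $\lceil n/b\rceil$, which at most doubles the size of the parse. Let the query time of Section~\ref{sec:shallow} be $O((h\log n)^C)$. We put $\tau'=\max(2,\lfloor\tau^{1/C}\rfloor)$, so that $\log\tau'=\Omega(\log\tau)$, and take the least $J\ge1$ with $(\tau')^J\ge\lceil n/b\rceil$. With these parameters Lemma~\ref{lem:height} replaces no character. It gives a parse of $S$ with $O(b\log_\tau(n/b))$ phrases and height $O(\tau'\log n)$, to which we apply Theorem~\ref{thm:shallow} and Corollary~\ref{cor:tree}.
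\end{proof}

We can start from the LZ77 parse, or from a bidirectional parse with $O(r)$ phrases, which every string has~\cite{NOP21}. Taking $\tau=n^{\epsilon/2}$ and $\tau=\log n$ gives the following.

\begin{corollary}\label{cor:lz}
Let $m$ be $z$, $r$, or the size of any bidirectional parse of $S$. For every constant $\epsilon>0$, we can support access to $\SA$ and $\ISA$ in $O(n^\epsilon)$ time with $O(m)$ words. We can also support it in $\log^{O(1)}n$ time with $O\bigl(m+m\frac{\log(n/m)}{\log\log n}\bigr)$ words.
\end{corollary}

\section{Incongruity-sensitive suffix-array access}
\label{sec:sensitive}

A query for the suffix starting at $q$ examines only contexts of length $O(\ell_q)$. It must, however, count their occurrences throughout $S$. We show that the rest of $S$ can be replaced by $O(b)$ masses. Discarding the interiors of phrases is the idea behind hybrid indexes~\cite{FGHP14}; the masses are what preserve the ranks.

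\begin{theorem}\label{thm:sensitive}
For every parse of $S[1\dd n]$ with $b$ phrases, every $\tau\ge2$ and every $\Lambda\in[2,n]$, there is a structure of $O(b\log_\tau\Lambda)$ words that, in $O(\tau\log^{O(1)}n)$ time, either answers an $\SA$ or $\ISA$ query correctly or reports failure. It does not fail if the queried suffix starts at a position $q$ with $\ell_q\le\Lambda$.
\end{theorem}

\begin{proof}
Let $V=F_{3\Lambda}$ be the fringe of the given parse. For $p\in V$, let $\mu(p)$ be the number of positions whose chains first meet $V$ at $p$, and let $\mu(p)=0$ outside $V$.

We claim that $\mu$ changes value $O(b)$ times. Treat the intervals of $V$ as explicit phrases, keep the remaining parts of the copied phrases with their shifts, and give every position mass 1. The resulting loads equal $\mu$ on $V$. The derivation of~\eqref{eq:trail} did not use the lengths of explicit phrases, so it applies here. There are $O(b)$ seeds, and each trail contains at most one position of $V$. Hence only $O(b)$ positions of $V$ have a load different from that of the preceding position. Since $V$ consists of $O(b)$ intervals, the claim follows.

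Take $\tau'$ as in the proof of Theorem~\ref{thm:arbitrary}, and the least $J$ with $(\tau')^J\ge6\Lambda$. Lemma~\ref{lem:height} gives a string $S'$ with a parse of size $O(b\log_\tau\Lambda)$ and height $O(\tau'\log n)$. Each position of $V$ has the same $3\Lambda$-context in $S'$ as in $S$, and following a chain until it meets $V$ preserves the $3\Lambda$-context in $S$. Therefore, for $R\le3\Lambda$, the number of positions of $S$ with a given $R$-context equals the total mass of the positions of $S'$ with that context. In particular, every $R$-context of $S$ occurs in $S'$.

We build the structures of Section~\ref{sec:shallow} for $S'$, with masses $\mu$, and run the rounds with $L\le\Lambda$. The ranks now refer to $S$, while $p$ is an occurrence of $P$ in $S'$. Each round relies on a characterization of the positions $a$ for which $a-d$ is an occurrence of $P$: the box in the first kind of round, and~\eqref{eq:extent} in the second. Both sides of each characterization depend only on the $R$-context of $a$. So, when we give each position of $S$ the membership and attributes that its context has in $S'$, the characterizations hold in $S$ too. Lemma~\ref{lem:contexts}(a) thus returns the counts for $S$, and Lemma~\ref{lem:contexts}(b) leads to an occurrence in $S'$ of the first $2L$ characters of the target.

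For a query $\ISA[q]$ we report failure if $q\notin V$. Otherwise $S$ and $S'$ agree on the $3\Lambda$-context of $q$, and we can use $p=q$. When an $\SA$ query stops with $\lo=\hi$, the string $P$ contains no $\#$, so its occurrence $p$ in $S'$ is its unique occurrence in $S$. In either kind of query, we report failure if $\lo<\hi$ once $L>\Lambda$, which implies $\ell_q>\Lambda$. Finally, a copied phrase is a repeated substring, so $\ell_q\le\Lambda$ implies $q\in V$.
\end{proof}

With $\tau=\log n$, the theorem shows that $O(b)$ words give polylogarithmic time for all suffixes with $\ell_q\le\log^cn$, for any fixed $c$. Corollary~\ref{cor:lz} handles the others in $O(n^\epsilon)$ time within the same space.

For a bound that varies smoothly with $\ell_q$, we build the structure for each $\Lambda=\min(n,2^{2^j})$, with $\tau=\max(2,\Lambda^{\epsilon/2})$. There are $O(\log\log n)$ structures of $O(b)$ words each. We try them in increasing order, and succeed with some $\Lambda\le\max(2,\ell_q^2)$.

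\begin{corollary}\label{cor:sensitive}
For every parse of $S[1\dd n]$ with $b$ phrases and every constant $\epsilon>0$, $O(b\log\log n)$ words suffice to compute $\ISA[q]$ from $q$, and $q$ from $\ISA[q]$, in $O(\ell_q^{\,\epsilon}\log^{O(1)}n)$ time.
\end{corollary}

\appendix

\section{Proof of Lemma~\ref{lem:boxes}}
\label{app:boxes}

We pad the list with dummy items so that its length is $N=2^\lambda\ge2$, and we break ties between attributes by item number. Let $B\le(h\log n)^{O(1)}$ be a power of two. We first show that, for one quickly computable total order and one weight, $O(N/B)$ words suffice to quickly find the rank of an item, the item of a given rank, and the total weight of a prefix.

\paragraph{One order.}
Let $G=N/B$ and $Q=B\lambda$. If $G<16Q^3$, then $N\le(h\log n)^{O(1)}$, so we store nothing and sort the list at query time. Otherwise we cut the sorted list into $G$ buckets of $B$ items. For each bucket we store its first item and the total weight preceding it. The bucket of an item is found by binary search. All three operations then reduce to listing the items of a given bucket, which we do with Hellman's tables~\cite{Hel80}, using limited independence as Fiat and Naor do~\cite{FN99}.

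A \emph{table} uses a function $\psi$ from buckets to items whose values are uniform and $2Q$-wise independent. A random polynomial of degree less than $2Q$ over the field with $N$ elements will do, and takes $O(Q)$ words. The \emph{walk} from a bucket $v_0$ is $v_0,\ldots,v_Q$, where $v_j$ is the bucket of the item $\psi(v_{j-1})$; we say that the walk \emph{covers} these $Q$ items. We start $m=\lfloor G/(4(Q+1)^2)\rfloor\ge G/(32Q^2)$ walks at independent uniform buckets. For each distinct final bucket, we store the start of one walk that ends there.

To search a table for the items of bucket $v$, we compute the walk from $v$. Whenever it visits a stored final bucket, we replay the stored walk and report the items of $v$ that it covers. This takes $O(Q^2)$ steps and finds every item of $v$ covered by a stored walk.

Fix an item $x$. Let $E_i$ be the event that walk $i$ repeats no bucket, covers $x$, and shares no bucket with any other walk. These events are disjoint, and each implies that a stored walk covers $x$. Until a bucket repeats, two walks evaluate $\psi$ at no more than $2Q$ arguments, all distinct, so they behave as if their items were independent and uniform. Walk $i$ therefore repeats no bucket and covers $x$ with probability at least
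\[\frac QN\left(1-\frac{(Q+1)^2}{2G}\right)\ge\frac Q{2N}.\]
Conditioned on any such outcome, another given walk meets walk $i$ or itself with probability at most $2(Q+1)^2/G$. By a union bound over the other walks, $\Pr[E_i]\ge Q/(4N)$. The table thus finds $x$ with probability at least $mQ/(4N)\ge1/(128BQ)$.

With $128BQ(\lambda+1)$ independent tables, all the items are found with probability at least $1/2$, and we fix such a choice. The tables take $O(BQ\lambda(m+Q))=O(G+Q^3)=O(G)$ words.

\paragraph{Boxes.}
Let there be $d$ attributes, one of which we take to be the item number, and include a unit weight. We build the structure above for each attribute, so that we can quickly compute the ranks $\rho_1,\ldots,\rho_d\in[0,N)$ of any item. For each $(e_1,\ldots,e_{d-1})\in[0,\lambda]^{d-1}$ and each weight, we also build it for the lexicographic order of the tuples
\[\bigl(\lfloor\rho_1/2^{e_1}\rfloor,\ldots,\lfloor\rho_{d-1}/2^{e_{d-1}}\rfloor,\rho_d\bigr).\]
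Binary searches turn a box into $d$ intervals of ranks. Splitting the first $d-1$ of them into dyadic intervals partitions the box into $O(\lambda^{d-1})$ sets, each contiguous in one of these orders. We locate each set by binary search and obtain its weight from two prefix sums. To find an item in a box, we use the unit weight and binary search on the item number.

The total space is $O(\lambda^{d-1}N/B)$ words. This is $O(t/\log n)$ for a suitable $B\le(h\log n)^{O(1)}$. \qed

\section{Proof of Lemma~\ref{lem:hierarchy}}
\label{app:hierarchy}

The padded string has $O(n^2)$ distinct substrings of length less than $2n$. We give them distinct positive names of $\nu=O(\log n)$ bits, and put $D=4\nu$. All three properties hold for $A_0=\mathbb Z$, the third vacuously.

Given $A_{k-1}$, we call two of its elements \emph{neighbours} if they are distinct and differ by less than $2^k$. By (a), neighbours are consecutive in $A_{k-1}$. If $a<a'$ are neighbours, then the name of $S[a\dd a')$ is both the \emph{right label} of $a$ and the \emph{left label} of $a'$. A label not defined in this way is 0.

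An element has colour 0 if both its labels are 0, and colour $\infty$ if they are equal and nonzero. Otherwise its colour is $2j+\beta$, where $j\in[0,\nu)$ is the lowest bit at which its labels differ and $\beta$ is that bit of its right label. This is one step of Cole and Vishkin's rule~\cite{CV86}. Neighbours $a<a'$ cannot have the same finite colour $2j+\beta$, for then both labels of $a'$ would have bit $j$ equal to $\beta$. We let $A_k$ consist of the elements whose colour is finite and smaller than the colour of each of their neighbours.

Two neighbours cannot both be chosen, which proves (a). Whether $a$ is chosen depends only on $S$ and $A_{k-1}$ within distance $2\cdot2^k$ of $a$. By induction it depends only on $S$ within distance $2\cdot2^k+4\cdot2^{k-1}=4\cdot2^k$, which proves (b).

For (c), start from an element of finite colour and move to a neighbour of smaller colour while there is one. This reaches $A_k$ in fewer than $2\nu$ steps, and so within distance $D2^{k-1}$. Under the hypothesis of (c), every element of $A_{k-1}$ in $I=[u-D2^{k-1},v+D2^{k-1}]$ therefore has colour $\infty$. If there is no such element, we apply induction. Otherwise each of them has neighbours on both sides and two equal labels. Together with the nearest element on each side of $I$, they cut an interval containing $I$ into copies of one string shorter than $2^k$. \qed

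\section{Proof of Lemma~\ref{lem:height}}
\label{app:height}

Fringes and $f$ refer to the given parse. Let $Z_R$ be the part of $F_R$ that lies in copied phrases. Let $I$ be an interval of length at most $R$ inside a copied phrase. We apply $f$ to $I$ once, and then again for as long as the image lies inside a single copied phrase. The final image $I^*$ is a translate of $I$, and $I^*\subseteq F_R$. Nested neighbourhoods of this kind are also the basis of the constructions in~\cite{KP18,SF26}.

We keep the explicit phrases and make the at most $2b$ positions of $Z_1$ explicit. Each run of $\#$ becomes an explicit character followed by at most one phrase with shift $-1$. For each $R=\tau,\tau^2,\ldots,\tau^J$, with $\rho=R/\tau$, we will cut $Z_R\setminus Z_\rho$ into $O(b)$ phrases with sources in $F_R$, so that every new chain starting there reaches $F_\rho$ after $O(\tau)$ stays. Each of these phrases will be mapped to its source by a positive power of $f$. Hence the sources have the right contents and there are no cycles, and the lemma follows.

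We split $Z_R$ into at most $2b$ \emph{pieces}, each an interval of length at most $R$ inside one copied phrase. Let $g:Z_R\to F_R$ translate each piece $I$ onto $I^*$. An orbit of $g$ is a subsequence of a chain, so it is finite and has no repetitions. To \emph{fence} a position means to mark all the positions of $Z_R$ within distance $\rho$ of it. We fence both ends of every piece, which marks all of $Z_\rho$.

\paragraph{Loops.}
Let $u$ be the left end of a piece. If $g^k(u)\in[u+1,u+\rho]$ for some $k\ge1$, take the least such $k$. The \emph{left loop} of the piece consists of the positions $q$ such that $g^j(q)$ is in the same piece as $g^j(u)$ for all $0\le j<k$. It is an interval starting at $u$, on which $g^k$ is a translation by at most $\rho$. Right loops are defined symmetrically. We fence the ends of all the loops.

A position of $Z_R$ is \emph{free} if it is unmarked and lies in no loop. If $q$ is free, then $[q-\rho,q+\rho]$ lies in the piece of $q$. We claim that if $q_0,\ldots,q_k$ are consecutive elements of an orbit, with $k\ge1$, and $q_0,\ldots,q_{k-1}$ are free, then $|q_k-q_0|>\rho$.

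Suppose not. By symmetry we may assume that $\eta=q_k-q_0\in[1,\rho]$. Choose $s<k$ minimizing the distance $d$ from $q_s$ to the left end $u$ of its piece. For every $j<k$, the interval $[q_j-d,q_j+\rho]$ lies in the piece of $q_j$. So for $x\in[-d,0]$, the position $q_s+x$ is mapped in $k-s$ steps to $q_0+\eta+x$, and in $s$ further steps to $q_s+\eta+x$, through a sequence of pieces that does not depend on $x$. Thus $g^k(u)=u+\eta$, and $q_s$ lies in the left loop of its piece, a contradiction.

\paragraph{Long orbits.}
The \emph{depth} of a position is the number of consecutive free positions at the start of its orbit. While some depth is at least $2\tau$, we take an orbit $q_0,q_1,\ldots$ whose start has depth exactly $2\tau$, \emph{charge} $q_0,\ldots,q_{\tau-1}$, and fence $q_\tau$.

For $j<\tau$, the map $g^{\tau-j}$ sends $[q_j-\rho,q_j+\rho]$ onto $[q_\tau-\rho,q_\tau+\rho]$. From then on, every position within distance $\rho$ of one just charged has depth at most $\tau$. A position has depth greater than $\tau$ when it is charged, so positions charged in different iterations are more than $\rho$ apart. By the claim, so are positions charged in the same iteration. Each piece therefore contains at most $\tau$ charged positions, and there are at most $2b$ iterations. In total we fence $O(b)$ positions.

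\paragraph{The phrases.}
We cut the marked positions outside $Z_\rho$ into $O(b)$ intervals $I$, each of length at most $\rho$ and inside one piece, and give each the source $I^*\subseteq F_\rho$. Each maximal interval of unmarked positions in a piece becomes one phrase. Since the ends of the loops are marked, such a phrase either lies inside a loop or is entirely free. In the first case we map it to its source by that loop's translation $g^k$, choosing either loop if there are two. In the second case we use $g$.

A new chain starting in $Z_R\setminus Z_\rho$ passes through fewer than $2\tau$ free positions before it reaches an explicit phrase, a marked position, or a phrase inside a loop. A phrase inside a loop has a shift of absolute value at most $\rho$, and at least $\rho$ marked positions on each side, so one stay in it leads to a marked position. A marked position is in $F_\rho$ or is mapped there in one step. The chain therefore reaches $F_\rho$ after at most $2\tau+1$ stays. \qed

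\begin{thebibliography}{99}\small

\bibitem{ACDI23} B.~Aronov, J.~Cardinal, J.~Dallant and J.~Iacono. A general technique for searching in implicit sets via function inversion. arXiv:2311.12471, 2023.

\bibitem{BFHMP24} H.~Bannai, M.~Funakoshi, D.~Hendrian, M.~Matsuda and S.~J. Puglisi. Height-bounded Lempel-Ziv encodings. In \emph{Proc.\ ESA}, 2024. arXiv:2403.08209.

\bibitem{BBM26} J.~Bibbens, L.~Borevitz and S.~McCauley. Space-efficient text indexing with mismatches using function inversion. arXiv:2604.01307, 2026.

\bibitem{BGJLTZ26} P.~Bille, I.~L. G{\o}rtz, R.~Jessen, J.~Li, S.~R. Tarnow and R.~Zhou. Logarithmic separation between LZ77 and LZ-End and grammar compression. arXiv:2610.32818, 2026.

\bibitem{BLRSSW15} P.~Bille, G.~M. Landau, R.~Raman, K.~Sadakane, S.~R. Satti and O.~Weimann. Random access to grammar-compressed strings and trees. \emph{SIAM J.\ Comput.}, 44(3), 2015.

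\bibitem{BG26} I.~Boneh and P.~Gawrychowski. Random access to LZ-End: faster and deterministic. arXiv:2607.14923, 2026.

\bibitem{Cha88} B.~Chazelle. A functional approach to data structures and its use in multidimensional searching. \emph{SIAM J.\ Comput.}, 17(3), 1988.

\bibitem{CLGNPU26} F.~Cicalese, Zs.~Lipt\'ak, T.~Gagie, G.~Navarro, N.~Prezza and C.~Urbina. Incongruity-sensitive access to highly compressed strings. arXiv:2602.04523, 2026.

\bibitem{CV86} R.~Cole and U.~Vishkin. Deterministic coin tossing with applications to optimal parallel list ranking. \emph{Inform.\ Control}, 70(1), 1986.

\bibitem{DK26} A.~Duyster and T.~Kociumaka. Random access in grammar-compressed strings: optimal trade-offs in almost all parameter regimes. arXiv:2602.10864, 2026.

\bibitem{FGHP14} H.~Ferrada, T.~Gagie, T.~Hirvola and S.~J. Puglisi. Hybrid indexes for repetitive datasets. \emph{Phil.\ Trans.\ R.\ Soc.\ A}, 372, 2014.

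\bibitem{FN99} A.~Fiat and M.~Naor. Rigorous time/space trade-offs for inverting functions. \emph{SIAM J.\ Comput.}, 29(3), 1999.

\bibitem{FW65} N.~J. Fine and H.~S. Wilf. Uniqueness theorems for periodic functions. \emph{Proc.\ Amer.\ Math.\ Soc.}, 16, 1965.

\bibitem{GNP20} T.~Gagie, G.~Navarro and N.~Prezza. Fully functional suffix trees and optimal text searching in BWT-runs bounded space. \emph{J.\ ACM}, 67(1), 2020.

\bibitem{Hel80} M.~E. Hellman. A cryptanalytic time-memory trade-off. \emph{IEEE Trans.\ Inf.\ Theory}, 26(4), 1980.

\bibitem{KU96} J.~K\"arkk\"ainen and E.~Ukkonen. Lempel-Ziv parsing and sublinear-size index structures for string matching. In \emph{Proc.\ WSP}, 1996.

\bibitem{KR87} R.~M. Karp and M.~O. Rabin. Efficient randomized pattern-matching algorithms. \emph{IBM J.\ Res.\ Dev.}, 31(2), 1987.

\bibitem{KK22} D.~Kempa and T.~Kociumaka. Dynamic suffix array with polylogarithmic queries and updates. In \emph{Proc.\ STOC}, 2022.

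\bibitem{KK23} D.~Kempa and T.~Kociumaka. Collapsing the hierarchy of compressed data structures: suffix arrays in optimal compressed space. In \emph{Proc.\ FOCS}, 2023. arXiv:2308.03635.

\bibitem{KP18} D.~Kempa and N.~Prezza. At the roots of dictionary compression: string attractors. In \emph{Proc.\ STOC}, 2018.

\bibitem{KS22} D.~Kempa and B.~Saha. An upper bound and linear-space queries on the LZ-End parsing. In \emph{Proc.\ SODA}, 2022.

\bibitem{KNP23} T.~Kociumaka, G.~Navarro and N.~Prezza. Toward a definitive compressibility measure for repetitive sequences. \emph{IEEE Trans.\ Inf.\ Theory}, 69(4), 2023.

\bibitem{LMN24} Zs.~Lipt\'ak, F.~Masillo and G.~Navarro. BAT-LZ out of hell. In \emph{Proc.\ CPM}, 2024.

\bibitem{MSU97} K.~Mehlhorn, R.~Sundar and C.~Uhrig. Maintaining dynamic sequences under equality tests in polylogarithmic time. \emph{Algorithmica}, 17(2), 1997.

\bibitem{NOP21} G.~Navarro, C.~Ochoa and N.~Prezza. On the approximation ratio of ordered parsings. \emph{IEEE Trans.\ Inf.\ Theory}, 67(2), 2021.

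\bibitem{SF26} H.~Shibata and Y.~Fujie. Sensitivity and size relationships of the Lempel-Ziv factorization. arXiv:2608.03351, 2026.

\bibitem{SS82} J.~A. Storer and T.~G. Szymanski. Data compression via textual substitution. \emph{J.\ ACM}, 29(4), 1982.

\end{thebibliography}

\end{document}
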